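# The rate of the inviscid limit for bounded vorticity

Claude

*Autonomous unpublished manuscript*

**Abstract.** For planar flows with bounded vorticity, the Navier–Stokes velocity has been expected to converge to the Euler velocity at the rate $\sqrt\nu$, while the known exponent decays exponentially in time. We prove that the rate $\sqrt\nu$ holds for $t\|\omega_0\|_\infty<1$, and for all times if $\omega_0$ is continuous and vanishes at infinity. We then prove that it fails in general: the optimal exponent does decay exponentially in time. Both results also hold for the $\alpha$-Euler approximation. The exponential loss in Yudovich's stability estimate is likewise unavoidable.

## 1. Introduction

Write $u[f]=\nabla^\perp(-\Delta)^{-1}f$, with $\nabla^\perp=(\partial_2,-\partial_1)$. On $\mathbb R^2$ we compare the Euler equation
$$\partial_t\omega+u\cdot\nabla\omega=0,\qquad u=u[\omega],$$
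with its regularisation
$$\partial_tq+v\cdot\nabla q=\nu\Delta q,\qquad v=(1-\alpha\Delta)^{-1}u[q],$$
for a common datum $\omega_0\in L^1\cap L^\infty$. The case $\alpha=0$ is Navier–Stokes, and $\nu=0$ is $\alpha$-Euler. Put $\varepsilon=\nu+\alpha\in(0,1]$.

**Previous results.** Yudovich's argument [Y] shows that the Euler velocity depends Hölder continuously in $L^2$ on its datum, with exponent $e^{-Ct}$. For Navier–Stokes, Chemin [Ch] proved $\|v(t)-u(t)\|_2\lesssim\nu^{\frac12e^{-Ct}}$; see also [CDE]. Seis [S] replaced $\nu$ by $\nu/|\log\nu|$ and obtained $\sqrt{\nu t}$ for $t\ll1/|\log\nu|$. He also stated the expectation that $\sqrt\nu$ is the right order globally in time.

The order $\sqrt\nu$ is known for Lipschitz velocities [CW], and exponents close to $1/2$ are known under logarithmic oscillation conditions [BEK]. For $\alpha$-Euler on the torus, the known bound is $\alpha^{\frac12e^{-Ct}}$ [ACS].

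The examples in [BC, DMS] show loss of regularity of a single solution. Those in [HHY] separate Navier–Stokes from a smooth steady Euler flow at times of order $\log(1/\nu)$. They do not give a loss in the rate at a fixed time.

**New results.** Let $J=\operatorname{dist}_{L^\infty}(\omega_0,C_c^\infty)\le\|\omega_0\|_\infty$.

**Theorem 1.** *If $2\le p<\infty$ and $pTJ<2$, then*
$$\sup_{t\le T}\|v(t)-u(t)\|_{L^2\cap L^p}\le C(\omega_0,p,T)\sqrt{\nu+\alpha}.$$

The exponent $1/2$ of $\nu$ cannot be raised even for radial data, where Navier–Stokes reduces to the heat equation.

Let $\mathcal X$ be the set of $\omega_0$ that are odd in each variable, are supported in the closed unit disc, and satisfy $|\omega_0|\le1$. It is complete in the $L^1$ metric. In the next two theorems $c,T_0>0$ are absolute constants.

**Theorem 2.** *Consider either Navier–Stokes or $\alpha$-Euler, and let $T\ge T_0$. For a residual set of $\omega_0\in\mathcal X$,*
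$$\limsup_{\varepsilon\to0}\ \varepsilon^{-\exp(-cT)}\,\|v(T)-u(T)\|_2=\infty .$$

In particular, a single datum works for all rational $T\ge T_0$.

**Theorem 3.** *Let $T\ge T_0$ and let $\mathcal O\subset\mathcal X$ be open and nonempty. For all small $\delta>0$ there are smooth $\omega_0,\omega_0'\in\mathcal O$ whose Euler velocities satisfy*
$$\|u(0)-u'(0)\|_2\le\delta,\qquad \|u(T)-u'(T)\|_2\ge\delta^{\exp(-cT)}.$$

Thus the estimates of Chemin and Yudovich are sharp for large times, up to the constant in the exponential. We do not determine that constant, or the first time at which the rate $\sqrt\nu$ can fail.

**Method.** Parts of our argument resemble the treatment of the $\alpha$-regularised thermal quasi-geostrophic model in [CHLMP, §§4–5]. There the error is measured below the regularity of the solutions, through an intermediate linear system whose velocity comes from the limiting solution. The filter supplies a Lipschitz bound. Similar linear problems appear in §2 and §7, and a similar Lipschitz bound in §3.

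We borrow the following ideas:

- the time-dependent Lebesgue exponent of [CDE];
- Loeper's displacement estimate [L], of which (1) below is an Eulerian form;
- the odd–odd hyperbolic flow of [BC, KS, Z];
- Orr's unmixing mechanism, and cascades of oscillatory layers as in [CM].

## 2. Proof of Theorem 1

If $\operatorname{div}U=0$, then $\operatorname{div}(U\cdot\nabla F-F\cdot\nabla U)=U\cdot\nabla\operatorname{div}F$. So if $(\partial_t+U\cdot\nabla-\nu\Delta)f=\operatorname{div}Z$ and $f(0)=\operatorname{div}F(0)$, then $f=\operatorname{div}F$, where
$$(\partial_t+U\cdot\nabla-\nu\Delta)F=F\cdot\nabla U+Z. \tag{1}$$
Moreover $\|u[f]\|_p\le C_p\|F\|_p$ for $1<p<\infty$.

Let $\mathcal R$ be the Fourier multiplier $(\xi_1^2-\xi_2^2)/|\xi|^2$. Bañuelos and Osękowski [BO] proved that, for $E\subset D$ with $2|E|<|D|<\infty$,
$$\int_{D\setminus E}|\mathcal R1_E|\le|E|+|E|\log\frac{|D|}{2|E|}.$$
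Let $\eta\in L^1$ with $|\eta|\le J'$. For $s\ge1$ put $E=\{\pm\mathcal R\eta>s\}$, so that $|E|\le\|\eta\|_2^2$. Choose $D_\tau\supset E\cup\{|\eta|>\tau\}$ of measure $3|E|+\|\eta\|_1/\tau$. Since $\int_E|\mathcal R1_E|\le|E|$,
$$s|E|\le\int|\eta||\mathcal R1_E|\le\int_0^{J'}\!\!\int_{D_\tau}|\mathcal R1_E|\,dx\,d\tau\le|E|\Big(J'\log\frac1{|E|}+C\Big).$$
Hence
$$|\{|\mathcal R\eta|>s\}|\le Ce^{-s/J'}.\tag{2}$$

Choose $J'>J$ and $\gamma$ with $pT<\gamma<2/J'$. Write $\omega_0=f_0+\eta_0$ with $f_0\in C_c^\infty$ and $|\eta_0|\le J'$. Our constants will depend on $\eta_0$ only through $J'$ and a bound for $\|\eta_0\|_1$. By approximation and uniqueness we may therefore assume $\eta_0\in C_c^\infty$.

Transport both pieces by $u$. The log-Lipschitz estimate bounds the support and a Hölder norm of $f$ on $[0,T]$, so $\nabla u[f]$ is bounded. For a unit vector $\theta$, the quantity $\theta\cdot\nabla u[\eta]\,\theta$ is one half of a rotated copy of $\mathcal R$ applied to $\eta$. Let $\mathfrak s$ be the largest eigenvalue of the symmetric part of $\nabla u$. Applying (2) in a sufficiently fine finite set of directions gives, for some $s_0$,
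$$\sup_{t\le T}\int_{\{\mathfrak s>s_0\}}\mathfrak s\,e^{\gamma\mathfrak s}\,dx\le C.\tag{3}$$

Apply (1) to $q-\omega$, with $U=u$, $Z=-(v-u)q+\nu\nabla\omega$ and $F(0)=0$. Put $G=F/\sqrt\varepsilon$ and $\langle G\rangle=(1+|G|^2)^{1/2}$. Define $k(t)\ge p$ by $1/k=1/p-(T-t)/\gamma$, so that $\dot k=-k^2/\gamma$. Set
$$Y=\int(\langle G\rangle^{k}-1)\,dx\asymp\|G\|_2^2+\|G\|_k^k .$$
For $l\in[2,k]$ we have $\|(1-\alpha\Delta)^{-1}u-u\|_l\lesssim\sqrt\alpha\,\|\nabla u\|_l$, and therefore
$$\|v-u\|_l\lesssim\sqrt\varepsilon\,(1+\|G\|_l).\tag{4}$$

Now differentiate $Y$. By (4) and Hölder's inequality, the source $-(v-u)q$ contributes at most $C(1+Y)$. The diffusion contributes at most $-k\nu\int\langle G\rangle^{k-2}|\nabla G|^2$. After integration by parts it absorbs the source $\nu\nabla\omega$, up to $C\frac\nu\varepsilon\int\omega^2\langle G\rangle^{k-2}\le C(1+Y)$. Thus
$$\dot Y\le k\int\mathfrak s\,|G|^2\langle G\rangle^{k-2}-\frac{k^2}\gamma\int\langle G\rangle^k\log\langle G\rangle+C(1+Y).$$
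Where $\gamma\mathfrak s\le k\log\langle G\rangle$, the second term absorbs the first. The region $\mathfrak s\le s_0$ contributes at most $CY$. Elsewhere $\langle G\rangle^k\le e^{\gamma\mathfrak s}$, and (3) applies. So $\dot Y\le C(1+Y)$, and (4) finishes the proof. ∎

## 3. Theorem 3 implies Theorem 2

For data in $\mathcal X$ we have $\|\operatorname{curl}v(t)\|_{C^{1/2}}\lesssim(\varepsilon\min(t,1))^{-3/4}$. For $\alpha$-Euler this follows from the filter. For Navier–Stokes it follows from Duhamel's formula and $\|vq\|_\infty\lesssim1$. The logarithmic estimate for $\nabla v$ then gives $\int_0^T\|\nabla v\|_\infty\lesssim T\log(1/\varepsilon)$ for $T\ge1$ and $\varepsilon\le1/2$.

Apply (1) to two regularised solutions, with $U=v$ and $Z=-(v-v')q'$. The $L^2$ estimate gives
$$\|v(T)-v'(T)\|_2\le\varepsilon^{-C_1T}\|u(0)-u'(0)\|_2,\tag{5}$$
with $C_1$ absolute.

Take the pair from Theorem 3 and put $\varepsilon=\delta^{1/(2C_1T)}$. The left side of (5) is at most $\delta^{1/2}$. For $T$ large, one of the two data therefore satisfies
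$$\|v(T)-u(T)\|_2\ge\tfrac13\varepsilon^{2C_1T\exp(-cT)}.$$
Enlarge $T_0$ so that $2C_1Te^{-cT}<e^{-cT/2}$. Then each set
$$\{\omega_0\in\mathcal X:\ \|v(T)-u(T)\|_2>k\,\varepsilon^{\exp(-cT/2)}\text{ for some }\varepsilon<1/k\}$$
is dense. It is open by (5), Yudovich's estimate, and the bound $\|u[f]\|_2\lesssim\|f\|_2$ for mean-zero $f$ supported in the unit disc. Intersecting over $k\in\mathbb N$ proves Theorem 2, with $c/2$ in place of $c$. ∎

The rest of the paper proves Theorem 3. We build a solution whose strain at the origin has size $N\gg1$ and reverses sign repeatedly. It carries wave packets $\zeta_0,\dots,\zeta_n$ of increasing area. If packet $j$ is undisturbed, the strain unmixes it and its Reynolds stress creates a multipole moment. That moment tilts packet $j+1$ enough to prevent its unmixing. Deleting packet $0$ therefore changes the fate of every later packet.

From now on, implicit constants are independent of $N$ but may depend on $n$ and $\mathcal O$. Constants called *absolute* depend on nothing.

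## 4. Odd–odd flows

Functions on the quadrant $\mathcal Q=(0,\infty)^2$ are extended oddly in both variables, and integrals are over $\mathcal Q$. Put $D_i=x_i\partial_i$ and $\|f\|_{(l)}=\sum_{|\gamma|\le l}\|D^\gamma f\|_\infty$. Write $(-\Delta)^{-1}f=x_1x_2H[f]$ and
$$V[f]=(u_1/x_1,\ u_2/x_2)=(H+D_2H,\ -H-D_1H).$$
This is the velocity in logarithmic coordinates.

We have $H[f](x)=\int k(x,y)\,y_1y_2f(y)\,dy$. Here, for a fixed unit vector $e\in\mathbb R^3$,
$$k(x,y)=\frac4\pi\ \underset{\theta,\theta'\in S^2}{\operatorname{average}}\ \big(|x_1e-y_1\theta|^2+|x_2e-y_2\theta'|^2\big)^{-2}.$$
Indeed, integrating in the two cosines gives the four logarithms of the method of images. It follows that $k$ is symmetric and
$$|\nabla^lk(x,y)|\lesssim|x-y|^{-4-l},\tag{6}$$
$$k(x,y)=\frac4{\pi|x|^4}\Big[1+\frac{2(x_1^2-x_2^2)(y_1^2-y_2^2)}{|x|^4}+O\Big(\frac{|y|^4}{|x|^4}\Big)\Big]\qquad(|y|\le|x|/2).\tag{7}$$
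The error bound in (7) persists under $D$-derivatives in either variable.

**Lemma 4.** *Let $f\in C_c^\infty(\mathcal Q)$ be supported in a fixed ball.*

*(a) If $e^{-CN}\le x_1,x_2\le C$, then $|D^\gamma V[f](x)|\lesssim N\|f\|_{(|\gamma|)}$.*

*(b) Let $A_f(x)=\frac4\pi\int_{|y|>|x|}y_1y_2|y|^{-4}f\,dy$. Then*
$$|V[f]-A_f(1,-1)|+|DV[f]|+|\nabla u[f]-A_f\operatorname{diag}(1,-1)|\lesssim\|f\|_{(2)}.$$

*(c) Suppose that $|f|\lesssim a$ and that $x_i\asymp\ell_i$ on $\operatorname{supp}f$, with $\ell_1\ell_2=P$. Then $P^{-1/2}\|u[f]\|_2\lesssim a\min(\ell_1,\ell_2)$. Suppose also that $f=a\chi\cos\Theta$, where for one index $i$ we have $|\chi|+|D_i\chi|\lesssim1$, $|D_i\Theta|\gtrsim K$ and $|D_i^2\Theta|\lesssim K$. Then $P^{-1/2}\|u[f]\|_2\lesssim a\ell_i/K$.*

*(d) For $w=u[f]$ and odd–odd $\varphi\in C_c^\infty(\mathbb R^2)$,*
$$\int f\,w\cdot\nabla\varphi=\int(\partial_2^2\varphi-\partial_1^2\varphi)w_1w_2+\partial_1\partial_2\varphi\,(w_1^2-w_2^2).$$

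*Proof.* (a) For the Biot–Savart kernel $\mathcal K$ we have $D_i(\mathcal K*f)=\mathcal K*D_if+(\mathcal K+D_i\mathcal K)*f$. All kernels obtained by iteration are homogeneous of degree $-1$ and smooth away from $0$. So $D^\gamma u_i$ is log-Lipschitz with constant $C\|f\|_{(|\gamma|)}$. It vanishes on $x_i=0$, and we divide by $x_i$.

(b) By scaling and symmetry, assume $|x|=1$ and $x_1\ge x_2$. Split $f=f_1+f_2$ smoothly, with $f_1$ supported in $B(x,1/4)$ and $f_2=0$ on $B(x,1/8)$. By (6) and (7), $H[f_2]-A_f$, $\nabla H[f_2]$ and $\nabla^2H[f_2]$ are $O(\|f\|_\infty)$ at $x$.

For $w=u[f_1]$, the fields $\partial_1^lw=u[\partial_1^lf_1]$ with $l\le2$ are $O(\|f\|_{(2)})$. The divergence and curl equations then bound $\nabla w$ and $\partial_2\partial_1w_2$. Since $w_2=0$ on $x_2=0$, they also bound $w_2/x_2$ and $\partial_1w_2/x_2$. This controls $V[f_1]$ and $DV[f_1]$.

(c) Write $\|u[f]\|_2^2=\int f\psi$ with $\psi=(-\Delta)^{-1}f$, and use Hardy's inequality $\|\psi/x_i\|_2\le2\|\partial_i\psi\|_2$. In the oscillatory case, first integrate by parts once in $x_i$.

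(d) Substitute $f=\operatorname{curl}w$ and integrate by parts, using $\operatorname{div}w=0$. ∎

## 5. A model flow

Fix $n\ge1$ and a large absolute constant $\Lambda$. Put $S=10^5$, $\kappa=500/501$, and
$$\beta_j=\kappa^j,\qquad b_j=\beta_j/\Lambda,\qquad h_j=e^{-N\beta_j},\qquad d_j=e^{-6Nb_j},$$
$$\lambda_j=h_j^{10},\qquad a_j=h_j^{50},\qquad r_j=h_j^{200},\qquad M_j=h_j^{-537},\qquad P_j=h_j^S.$$
Packet $j$ will have area $\asymp P_j$, amplitude $a_j$, and about $M_j$ oscillations. Note that
$$P_{j-1}=r_jP_j,\qquad M_jr_j^2a_j^2\lambda_j^4=h_j^3.\tag{8}$$

In the coordinates $\xi_i=-N^{-1}\log x_i$, the model flow is
$$\dot\xi=\mathcal A(\rho,t)\,(-1,1),\qquad\rho=\min(\xi_1,\xi_2).$$
It conserves $\sigma=(\xi_1+\xi_2)/2$. We now define $\mathcal A$, which does not depend on $N$.

**Profiles.** Let $\vartheta$ be smooth and nondecreasing, equal to $0$ on $(-\infty,1]$ and to $1$ on $[2,\infty)$. Choose a smooth $f_-\ge-1$ with $f_-(s)=s$ on $[0,1]$, $f_->0$ on $(0,2]$, and $f_-=-1$ on $[3,\infty)$. Put $f_+=f_-+2\vartheta$ and
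$$\mathcal A_j^\pm(s)=\vartheta(s/s_*)\,b_jf_\pm(s/b_j),$$
where $s_*\le b_{n+1}/8$ is fixed below. Choose an absolute $C_0\ge1$ such that every convex combination of $\mathcal A_j^+$ and $\mathcal A_{j+1}^+$ is at least $6b_j/C_0$ on $[b_j/4,\infty)$.

**Schedule.** A *switch* interpolates between two profiles in unit time, using a smooth monotone step that is constant near its endpoints. For $0\le j\le n$, epoch $j$ consists of three parts:

1. Hold $\mathcal A_j^+$, then switch to $\mathcal A_j^-$.
2. Hold $\mathcal A_j^-$, then switch to $\mathcal A_j^+$.
3. Hold $\mathcal A_j^+$ for time $C_0$, then switch to $\mathcal A_{j+1}^+$.

Epoch $0$ starts at time $0$, and epoch $n+1$ holds $\mathcal A_{n+1}^+$ forever. Let $\tau_j$ be the time $C_0$ after the start of epoch $j$. Let $\xi^j$ be the trajectory with $2\sigma=S\beta_j$ and $\xi_2^j(\tau_j)=b_j$. By time $\tau_j+C_0$ it has entered the zone $\rho\ge3b_j$, where $\mathcal A=\mathcal A(\infty,t)$. In that zone the speed during the holds of epoch $j$ is $\pm b_j$.

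Choose the length of the first hold so that the maximum of $\xi_2^j-\xi_1^j$ in epoch $j$ is $537\beta_j$. Choose the length of the second so that $\xi_2^j-\xi_2^{j+1}=10\beta_{j+1}$ at time $\tau_{j+1}+C_0$. This time is $3C_0+2$ after the second hold ends, so $\xi_2^j$ turns at $10\beta_{j+1}+O(b_j)$, with an absolute constant. For large $\Lambda$ it therefore stays in the zone $\rho\ge3b_j$, and both choices are possible.

*Each of the epochs $0,\dots,n$ has length at most an absolute constant $C_2$.* We work on $[0,T_n]$ with $T_n=\tau_{n+1}$, and take $s_*=b_{n+1}e^{-T_n}/8$. The lengths do not depend on $s_*$.

Let $t_j^{\rm in}<t_j^{\rm out}$ be the two times in epoch $j$ at which $\xi_2^j=S\beta_j/4$. The construction gives
$$\xi_2^j=b_je^{t-\tau_j}\quad(t\le\tau_j),\qquad\xi^{j-1}-\xi^j=(190,10)\beta_j\quad(t\ge\tau_j+C_0),\tag{9}$$
and $\xi_2^{j-1}\ge10\beta_j-Cb_j$ for $t\ge t_{j-1}^{\rm in}$, with $C$ absolute. Using $200\beta_j=S(\beta_{j-1}-\beta_j)$, we also get, on $[0,T_n]$,
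$$\xi_1^j\ge S\beta_j/4,\qquad\rho(\xi^0)>\rho(\xi^1)>\dots>\rho(\xi^n)>0.\tag{10}$$

The next lemma provides a vorticity that generates this strain.

**Lemma 5.** *There is a Lipschitz function $m(\xi,t)$, constant along trajectories and bounded by an absolute constant $m_*\ge1$, such that $m(\cdot,0)\in C_c^\infty(\mathcal Q)$ and*
$$m((s,s),t)=\tfrac\pi2\,\partial_s\mathcal A(s,t).\tag{11}$$
*For each $j$, every trajectory in its support has either $\sigma\le3b_j$, or $\xi_1\le b_j$ for all $t\ge\tau_j$.*

*Proof.* We first prove two facts.

**(F)** *If $\sigma\le3b_l$ and $\xi_2\ge\xi_1$ at some time in epoch $l$, then $\xi_1\le\min(\sigma,b_{j-1}/4)$ for all $j>l$ and $t\ge\tau_j$.*

In epoch $l$, the coordinate $\xi_2$ decreases only where $\rho>2b_l$. So $\xi_2\ge\min(\sigma,2b_l)$ at the end of the epoch. The choice of $C_0$ gives the claim at $\tau_{l+1}$. Afterwards $\dot\xi_1=-\vartheta(\xi_1/s_*)\xi_1$. The claim follows by induction, because epochs last longer than $1$ and $\kappa>1/2$.

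A switch in epoch $l$ changes $\partial_s\mathcal A$ only on an interval. This interval is $[b_l,2b_l]$ for the first two switches and $[b_{l+1},3b_l]$ for the third.

**(U)** *A trajectory with $\sigma$ in this interval that meets the diagonal during the switch crosses it transversally, and meets it at no other time.*

Transversality holds because $\mathcal A(\sigma,t)>0$. By (F), there is no meeting after $\tau_{l+1}$. Before $\tau_{l+1}$, the coordinate $\xi_2$ is nondecreasing. For the first two switches this is because $\mathcal A\ge0$ on $[0,2b_l]$. For the third, $\mathcal A\ge0$ everywhere from the start of the preceding hold, and before that $\xi_2\le b_l/4$ by the choice of $C_0$. This proves (U).

Let $\theta(\xi)$ be the first time at which the trajectory from $\xi$ has $\xi_2\ge\xi_1$, or $T_n$ if there is none. Define
$$m(\xi,0)=\tfrac\pi2\,\vartheta(2\xi_1/s_*)\,\vartheta(2\xi_2/s_*)\,\partial_s\mathcal A(\sigma,\theta(\xi)).$$
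Write $\partial_s\mathcal A(\sigma,t)=(\mathcal A_0^+)'(\sigma)+\sum_k\chi_k(t)\Delta_k(\sigma)$, with one step $\chi_k$ for each switch.

Fix $k$ and take $\sigma$ in the corresponding interval. Trajectories with the same $\sigma$ keep their order. By (U), a trajectory therefore visits the diagonal only before the switch, or only after it, or exactly once during it. Hence $\chi_k(t)=\chi_k(\theta)$ at every visit. This proves (11); the cutoffs do not matter, because points with $\rho\le s_*$ do not move.

A trajectory that crosses during the switch has until then solved the smooth equation $\dot\xi_2=\mathcal A(\xi_2,t)$. The implicit function theorem, and the constancy of $\chi_k$ near the endpoints, show that $\chi_k(\theta)\Delta_k(\sigma)$ is smooth.

Finally, if $m\ne0$ and $\theta$ lies in epoch $l$, then $\sigma\le3b_l$. If also $\sigma>3b_j$, then $l<j$ and (F) applies. ∎

## 6. Euler solutions that follow the model

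Let $R_j(t)$ be the rectangle $\{x_i\asymp e^{-N\xi_i^j(t)},\ i=1,2\}$. Its implicit constants will be enlarged finitely many times. Fix $\varpi_0\in C_c^\infty(\mathcal Q)$. Consider Euler solutions
$$\omega=\varpi+g+\sum_{i=0}^n\zeta_i$$
in which every summand is transported by $u$. Initially $\varpi=\varpi_0$ and $g=m(\xi(x),0)$. Each $\zeta_i(0)$ is smooth, is supported in $R_i(0)$, and satisfies $|\zeta_i|\le a_i$. Some packets may be absent.

By (10), the rectangles are radially separated. So, as long as $\operatorname{supp}\zeta_l\subset R_l$, (6) gives
$$|D^\gamma V[\zeta_l](x)|+|\nabla u[\zeta_l](x)|\lesssim\frac{a_lP_l^2}{\max(|x|,|y|)^4}\lesssim a_l\qquad(x\in R_i,\ y\in R_l,\ i\ne l).\tag{12}$$

**Lemma 6.** *For large $N$, the following hold on $[0,T_n]$.*

*(i) Where $\xi(x)\in[0,S+1]^2$, we have $V[\zeta_i]=O(Na_i)$ and*
$$V[\omega]=N\mathcal A(\rho,t)(1,-1)+O(1),\qquad\nabla u[\varpi+g]=N\mathcal A(\rho,t)\operatorname{diag}(1,-1)+O(1).$$

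*(ii) $\operatorname{supp}\zeta_i\subset R_i$, $\|Dg\|_\infty\lesssim1/N$ and $\|g\|_{(2)}\lesssim1$.*

*(iii) The support of $\varpi+g$ is at distance $\gtrsim d_j$ from $R_j$. For $t\ge\tau_j$ it is at distance $\gtrsim d_{j+1}$ from the origin.*

*Proof.* The velocity is log-Lipschitz uniformly in $N$, and the axes are invariant. So $\varpi$ stays in a fixed compact subset of $\mathcal Q$, while the other summands stay within $e^{-c'N}$ of the origin for some $c'>0$. Their velocity is uniformly smooth near $\operatorname{supp}\varpi$. The usual Euler estimates then bound every $C^l$ norm of $\varpi$ uniformly in $N$.

We bootstrap the bound $\|Dg\|_\infty+\|D^2g\|_\infty\le1$. Polar coordinates, (11) and the Lipschitz bound on $m$ give $A_{m\circ\xi}=N\mathcal A(\rho,t)+O(1)$. Put $E=\|g-m\circ\xi\|_\infty$. By Lemma 4(a,b),
$$V[\omega]=N\mathcal A(\rho,t)(1,-1)+O(1+NE).$$
Comparing the transport equations for $g$ and $m\circ\xi$ gives $E(t)\lesssim\int_0^t(E+1/N)$. So $E\lesssim1/N$, which proves (i). Particles therefore follow model trajectories to within $O(1/N)$ in $\xi$. In particular $\operatorname{supp}\zeta_i\subset R_i$.

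For (iii), use the alternative in Lemma 5. If $\sigma\le3b_j$, both coordinates of the particle are $\gtrsim d_j$, whereas $x_1\lesssim P_j^{1/4}$ on $R_j$. Otherwise the particle has $x_1\gtrsim e^{-Nb_j}$ for $t\ge\tau_j$, and $\xi_2(\tau_j)\ge5b_j$. Below $b_j$ and before $\tau_j$, its coordinate $\xi_2$ solves the same equation as $\xi_2^j$. So $\xi_2-\xi_2^j$ is positive on $[0,\tau_j]$, uniformly by compactness. The distance to $R_j$ is then $\gtrsim e^{-Nb_j}$. In both cases $\rho\le3b_j$ for $t\ge\tau_j$, which gives the second claim.

It remains to close the bootstrap. Put $G=1+\|D^3g\|_\infty$. In a unit logarithmic neighbourhood of $\operatorname{supp}g$, the packets contribute $o(1)$ to $D^\gamma V[\omega]$ for $|\gamma|\le3$, by (iii) and (6). There Lemma 4 gives $|DV|\lesssim1$ and $|D^3V|\lesssim NG$. The first bound yields $\|Dg\|_\infty\lesssim1/N$. By interpolation,
$$|D^2V|\lesssim(NG)^{1/2},\qquad\|D^2g\|_\infty\lesssim(G/N)^{1/2}.$$
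Differentiating $\partial_tg+V\cdot Dg=0$ three times gives $\dot G\lesssim G$. Hence $\|D^2g\|_\infty\lesssim N^{-1/2}$, and the bootstrap closes. ∎

**Lemma 7.** *Let $\tilde\omega$ be the solution whose datum is that of $\omega$ with the packets $i\le j$ deleted. For $t\le\tau_{j+1}$,*
$$\Big|V\Big[\omega-\sum_{i\le j}\zeta_i-\tilde\omega\Big]\Big|\lesssim NP_j^{3/2}\quad\text{on }R_0\cup\dots\cup R_j.$$

*Proof.* Let $X,\tilde X$ be the two flows, and put $\Gamma=\varpi+g$. For $l>j$, let $e_l$ be the supremum of $|X-\tilde X|$ over $\operatorname{supp}\zeta_l(0)$. Define
$$E=P_j^{3/2}+\|\Gamma-\tilde\Gamma\|_\infty+\sum_{l>j}P_l^{3/4}e_l.$$
There are three kinds of contribution to the differences of $u$ and of $V$.

- $\Gamma-\tilde\Gamma$ contributes $O(E)$ to $u$ and $O(NE)$ to $V$.
- A packet $i\le j$ contributes $O(P_i^2d_i^{-5})=O(E)$ to both, at distance $\gtrsim d_i$ from $R_i$.
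- For $l>j$, the difference $\zeta_l-\tilde\zeta_l$ contributes $O(P_ld_l^{-6}e_l)=O(E)$ to both, at distance $\gtrsim d_l$ from $R_l$. To see this, write $H$ in Lagrangian variables and use (6).

The required distances hold on $\operatorname{supp}\tilde\Gamma$ by Lemma 6. For $l>j$, the rectangle $R_l$ is at distance $\gtrsim e^{-Nb_l}$ from every other rectangle, by (9) and (10).

We have $(\partial_t+u\cdot\nabla)(\Gamma-\tilde\Gamma)=-(V-\tilde V)\cdot D\tilde g-(u-\tilde u)\cdot\nabla\tilde\varpi$. This is $O(E)$, because $D\tilde g=O(1/N)$.

For $l>j$, the standard kernel estimate [MP, Ch. 2] bounds the difference of the self-induced velocities along $X$ and $\tilde X$ by $Ca_le_l(1+|\log e_l|)\lesssim e_l+E$. By Lemma 6 and (12), the remaining velocity has Lipschitz constant at most $N\xi_2^l+C$ on $R_l$. Thus $\dot e_l\le(N\xi_2^l+C)e_l+CE$. By (9), $e_l(t)\lesssim e^{Nb_l}\int_0^tE$.

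Since $P_l^{3/4}e^{Nb_l}\le1$, we obtain $E\lesssim P_j^{3/2}+\int_0^tE$. So $E\lesssim P_j^{3/2}$, and the lemma follows. ∎

## 7. The chain of packets

### 7.1. Definition

We choose the packets in the order $j=n,\dots,0$. Let $\tilde\omega$ be the solution containing only the packets $i>j$. We drop the index $j$ from the parameters and from $t^{\rm in},t^{\rm out}$.

On $[t_{j-1}^{\rm out},t^{\rm out}]$, or on $[t^{\rm in},t^{\rm out}]$ if $j=0$, the support of $\tilde\omega$ is at distance $\gtrsim d$ from the origin. By (7) and Lemma 6, for $|x|\ll d$,
$$H[\tilde\omega]=A(t)+B(t)(x_1^2-x_2^2)+O(|x|^4/d^4),\qquad A=N\mathcal A(\infty,t)+O(1),\quad|B|\lesssim d^{-2}.\tag{13}$$
Define $\ell(t)$ by $\dot\ell=A(\ell_1,-\ell_2)$ and $\ell(t^{\rm in})=(P^{3/4},P^{1/4})$. Put
$$z_i=x_i/\ell_i,\qquad L=\ell_1/\ell_2,\qquad c_j=-2\lambda^2\int_{t_{j-1}^{\rm out}}^{t^{\rm in}}B\ell_2^2\,dt,\qquad c_0=0.$$
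On $[t^{\rm in},t^{\rm out}]$ the rectangle $R_j$ is $\{z_i\asymp1\}$. The aspect ratio $L$ rises from $P^{1/2}$ to $\asymp M$ and returns to $\asymp P^{1/2}$.

On at least one of the intervals $I=(1,2)$ and $I=(3,4)$,
$$|c_jz_2^2+2\lambda^2|\gtrsim|c_j|+\lambda^2\qquad(z_2\in I).\tag{14}$$
Choose such an $I$. Let $0\le\chi\le1$ be a fixed nonzero bump function supported in $(1,2)\times I$, and put
$$\zeta_*=a\chi(z)\cos(Mz_1+z_2/h).$$
Define $\zeta_j(0)$ as the pull-back of $\zeta_*(t^{\rm in})$ by the flow of $\tilde\omega$. By Lemma 6, it is supported in $R_j(0)$.

From now on, $\omega$ contains either all these packets or all except packet $0$. Put
$$\langle\varphi\rangle=\int\zeta_j\,\varphi(z)\,dz,\qquad\mu_j=\langle z_1z_2^3\rangle(t^{\rm out}).$$
Call packet $j$ **on** if $|\mu_j|\ge a_j^2h_j^3$, and **off** if $|\mu_j|\le a_j^2\lambda_j^2$. Absent packets, including "packet $-1$", have $\mu_j=0$ and are off.

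**Proposition 8.** *Let $N$ be large and let packet $j$ be present. If packet $j-1$ is off, then packet $j$ is on. If packet $j-1$ is on, then packet $j$ is off.*

### 7.2. The intermediate linear problem

Let $U=u[\tilde\omega]$ for $t\le t^{\rm in}$, and $U=u[\tilde\omega]+\sum_{i<j}u[\zeta_i]$ afterwards. Let $\zeta^\flat$ be $\zeta_j(0)$ transported by $U$.

On $[t^{\rm in},t^{\rm out}]$, (12) and (13) show that the velocity of $U$ in the $z$ coordinates is $O(r^2)$ in every $C^l$ norm. Let $\Psi_t$ be its flow from $t^{\rm in}$. Then
$$\zeta^\flat=\zeta_*\circ\Psi_t^{-1},\qquad\Psi_t^{-1}=\mathrm{id}+O(r^2).\tag{15}$$

Write $w=u[\zeta_j]$ and $\|\cdot\|_*=P^{-1/2}\|\cdot\|_2$. Let $\mathcal T\subset[t^{\rm in},t^{\rm out}]$ be the interval on which $L\ge r^{-1/2}$. Let $\phi$ be $z_1z_2^3$, cut off outside $R_j$ at the scale $\max(\ell_1,\ell_2)$ in $x_1$ and the scale $\ell_2$ in $x_2$.

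**Lemma 9.** *On $[t^{\rm in},t^{\rm out}]$ we have $\|w-u[\zeta^\flat]\|_*\lesssim a^2\ell_2$. At $t^{\rm out}$,*
$$|\langle\varphi\rangle|\lesssim Na^2\|\varphi\|_{C^1},\qquad|\langle z_1z_2\rangle|\lesssim a^3,\tag{16}$$
$$\mu_j=\frac1P\int_{\mathcal T}\!\int\partial_{x_2}^2\phi\ w_1w_2\,dx\,dt+O(a^3).\tag{17}$$

*Proof.* Put $\hat\ell_i=e^{-N\xi_i^j}$, which is $\asymp\ell_i$ on $[t^{\rm in},t^{\rm out}]$. We first claim that
$$\|u[\zeta^\flat]\|_*\lesssim a\hat\ell_1/M\quad\text{on }[0,t^{\rm out}].\tag{18}$$
For $t\ge t^{\rm in}$, this follows from (15) and Lemma 4(c).

For $t\le t^{\rm in}$, Lemma 4(b), (6) and (12) show that $V=V[\tilde\omega]$ satisfies, on $R_j$,
$$|DV|\lesssim1,\qquad|D^2V|\lesssim d^{-7},\qquad|D_1V|+|D_1DV|\lesssim x_1d^{-7}\lesssim P^{1/2}.$$
Let $Y$ be the flow from $t$ to $t^{\rm in}$ in logarithmic coordinates. The variational equations give $D_1Y=(1,0)+O(P^{1/2})$ and $D_1^2Y=O(P^{1/2})$. So Lemma 4(c) applies with $i=1$ and $K=M$, which proves (18).

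Next write $\zeta_j-\zeta^\flat=\operatorname{div}F$ using (1), with $Z=-(u-U)\zeta_j$ and $F(0)=0$. By Lemma 6(i), $F$ is supported in $R_j$. There $|\nabla U|\le N|\dot\xi_1^j|+C$ in operator norm, and
$$|u-U-w|\lesssim NP^{1/2}\hat\ell_1\ll a\hat\ell_1/M.$$
Indeed, Lemma 7 applies and $\hat\ell_1\ge P$. Before $t^{\rm in}$, the older packets add at most $CP^2/\hat\ell_2^3\lesssim P^{1/2}\hat\ell_1$.

Since $\|w\|_*\lesssim\|F\|_*+a\hat\ell_1/M$, the $L^2$ estimate for (1) gives
$$\frac d{dt}\|F\|_*\le(N|\dot\xi_1^j|+C)\|F\|_*+Ca^2\hat\ell_1/M.$$
While $\hat\ell_1$ increases, $N|\dot\xi_1^j|$ is its logarithmic derivative, so $\|F\|_*\lesssim a^2\hat\ell_1/M$. Afterwards $N|\dot\xi_1^j|$ is the logarithmic derivative of $\hat\ell_2$. Since $\hat\ell_1/M\le\hat\ell_2$ throughout, we get $\|F\|_*\lesssim a^2\hat\ell_2$. This is the first assertion.

At $t^{\rm in}$, the bound $\|F\|_*\lesssim a^2\ell_1/M$ and the oscillation of $\zeta_*$ give $|\langle\varphi\rangle|\lesssim(a/M)\|\varphi\|_{C^1}$. The moments evolve by
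$$\frac d{dt}\langle\varphi\rangle=\big\langle(V[\omega]-(A,-A))\cdot D\varphi\big\rangle.\tag{19}$$
Here $V[\omega]-(A,-A)=V[\zeta_j]+O(r^2)=O(Na)$. This proves the first bound in (16).

Apply Lemma 4(d) to $\phi$, and to $x_1x_2/P$ cut off at radius $\asymp\max(\ell_1,\ell_2)$. All second derivatives of these two functions are $O(1/P)$, except that $\partial_{x_2}^2\phi=O(\ell_2^{-2})$ when $L\ge1$. So the contribution of $V[\zeta_j]$ to (19) is
$$O\big(\|w\|_*^2/P\big)\ \text{ for }z_1z_2,\qquad O\big(\|w\|_*^2/\min(P,\ell_2^2)\big)\ \text{ for }z_1z_2^3.\tag{20}$$
We always have $\|w\|_*\lesssim a\min(\ell_1,\ell_2)$. On $\mathcal T$ this gives $\|w\|_*^2\lesssim a^3P$. Outside $\mathcal T$, (18) also gives $\|w\|_*\lesssim a^2\ell_2$, so $\|w\|_*^2\lesssim a^3\min(P,\ell_2^2)$. The remaining assertions follow. ∎

### 7.3. The effect of the preceding packet

Put $\bar\lambda=\lambda h^{-1/10}$.

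**Lemma 10.** *We have $|c_j|\lesssim\bar\lambda^2$. There is a number $\mu'$ with $|\mu'|\asymp|\mu_{j-1}|$ such that, for $t\in\mathcal T$ and in $C^2(\{z_i\asymp1\})$,*
$$\Psi_t^{-1}-\mathrm{id}=-\frac{r^2\mu'}{\pi Nb}\Big[\nabla_z^\perp\Big(\frac{c_j}{z_1z_2}+\frac{\lambda^2}{3z_1z_2^3}\Big)+o(|c_j|+\lambda^2)\Big]+O(Nr^2a^2\bar\lambda^4).$$

*Proof.* For $j\ge1$ put $\ell'=(r\ell_1/\lambda,\lambda\ell_2)$, and let $t_*=\min\mathcal T$. By (9), $\ell_i'\asymp e^{-N\xi_i^{j-1}}$ on $[t_{j-1}^{\rm out},t_*]$. On that interval, for $\Lambda$ large,
$$\ell_2'/d\lesssim\lambda e^{CNb}\le\bar\lambda,\qquad\ell_1'/\ell_2'\lesssim r^{1/2}\lambda^{-2}=h^{80}.$$
The first bound gives $|c_j|\lesssim\bar\lambda^2$.

Up to $O(r^4)$, the map $\Psi_t^{-1}-\mathrm{id}$ is minus the time integral of the $z$-velocity at fixed $z$. By (12) and (13), the flow $\tilde\omega$ and the packets $i\le j-2$ contribute $O(r^4)$. During $\mathcal T$, packet $j-1$ contributes $O(r^2L^{-2})=O(r^3)$. These terms fit in the stated error. It remains to treat packet $j-1$ on $[t^{\rm in},t_*]$, and we may assume that it is present.

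*Its moments.* Let $\langle\cdot\rangle'$ denote the moments of $\zeta_{j-1}$ in the coordinates $x_i/\ell_i'$, and put $\mu'=\langle z_1z_2^3\rangle'(t_{j-1}^{\rm out})$. At that time these coordinates differ from those of stage $j-1$ by bounded factors. So $|\mu'|\asymp|\mu_{j-1}|$, and (16) holds for $\langle\cdot\rangle'$.

On $[t_{j-1}^{\rm out},t_*]$, the flow of $\tilde\omega$ is uniformly Lipschitz in these coordinates. By Lemmas 6 and 7, the true flow differs from it by $O(Na)$. Hence, throughout this interval,
$$|\langle\varphi\rangle'|\lesssim Na^2\|\varphi\|_{C^1}.\tag{21}$$

Now use (19) for $\langle z_1z_2\rangle'$ and $\langle z_1z_2^3\rangle'$. By (20), self-interaction contributes $O(a^2\ell_1'/\ell_2')$. By (12) and (21), the other packets $i\le j$ contribute $O(Na^3)$. The error from Lemma 7 is smaller still. For $\tilde\omega$, (13) gives $V-(A,-A)=O(\bar\lambda^2)$ and $V_1+V_2=-2B|x|^2+O(\bar\lambda^4)$, both with $D$-derivatives. Using (21) again,
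$$\frac d{dt}\langle z_1z_2^3\rangle'=O(Na^2\bar\lambda^2),\qquad\frac d{dt}\langle z_1z_2\rangle'=-2B\lambda^2\ell_2^2\langle z_1z_2^3\rangle'+O(Na^2\bar\lambda^4).$$
After $t^{\rm in}$, the factor $|B|\ell_2^2\lesssim P^{1/2}d^{-2}$ is negligible. So on $[t^{\rm in},t_*]$,
$$\langle z_1z_2^3\rangle'=\mu'+O(Na^2\bar\lambda^2),\qquad\langle z_1z_2\rangle'=c_j\mu'+O(Na^2\bar\lambda^4).$$

*Its field.* Insert these values in (7), where now $|y|/|x|\lesssim\lambda$, and bound the remainder by (21). The $z$-velocity induced on $R_j$ is $\nabla_z^\perp$ of
$$\frac4\pi r^2\mu'z_1z_2\Big[\frac{c_j}{(Lz_1^2+z_2^2/L)^2}-\frac{2\lambda^2(z_1^2-z_2^2/L^2)}{(Lz_1^2+z_2^2/L)^4}\Big]+O(Nr^2a^2\bar\lambda^4),$$
with the error bounded in every $C^l$ norm.

On this interval $dt=(1+O(1/N))\,dL/(2NbL)$, and $L$ runs from $P^{1/2}$ to $r^{-1/2}$. Substitute $L=sz_2/z_1$ and use
$$\int_0^\infty\frac{ds}{s(s+1/s)^2}=\frac12,\qquad\int_0^\infty\frac{(1-s^{-2})\,ds}{s(s+1/s)^4}=-\frac1{12}.$$
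This gives the stated formula. ∎

### 7.4. Proof of Proposition 8

By (15), $\zeta^\flat$ has the phase $\Theta=M(\Psi_t^{-1})_1+h^{-1}(\Psi_t^{-1})_2$. By (8),
$$MNr^2a^2\bar\lambda^4=Nh^{2.6}\ll h^2.$$

**Suppose packet $j-1$ is on.** Then $|\mu'|\gtrsim(a^2h^3)^{1/\kappa}\ge a^2h^4$. Therefore
$$K:=Mr^2|\mu'|(|c_j|+\lambda^2)/N\gtrsim h^{-13}/N\gg h^{-12}.$$
We have
$$\partial_{z_2}^2\Big(\frac{c_j}{z_1z_2}+\frac{\lambda^2}{3z_1z_2^3}\Big)=\frac{2(c_jz_2^2+2\lambda^2)}{z_1z_2^5}.$$
So Lemma 10 and (14) give $|D_2\Theta|\asymp K$ and $|D_2^2\Theta|\lesssim K$ on $\operatorname{supp}\zeta^\flat$, for $t\in\mathcal T$. Lemmas 4(c) and 9 yield $\|w\|_*\lesssim ah^{12}\ell_2$. By (17), $|\mu_j|\lesssim a^2h^{24}\ll a^2\lambda^2$. So packet $j$ is off.

**Suppose packet $j-1$ is off.** Then $|\mu'|\lesssim a^2\lambda^2$. Lemma 10 gives $M|\Psi_t^{-1}-\mathrm{id}|\lesssim h^2$, so $\zeta^\flat=\zeta_*+O(ah^2)$ on $\mathcal T$.

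Write $\zeta_*=a\chi\cos(\eta\cdot x)$ with $\eta=(M/\ell_1,1/(h\ell_2))$. On $\mathcal T$, each $x$-derivative of $\chi$ costs at most $C/\ell_2\le Ch|\eta|$. So $-\Delta(\zeta_*/|\eta|^2)-\zeta_*$ is a sum of waves with wave vector $\eta$ and amplitude $O(ah)$. Apply Lemma 4(c) to these waves with $i=2$ and $K=1/h$, and apply its first bound to $\zeta^\flat-\zeta_*$. Together with Lemma 9, this gives
$$w=-a\chi\sin(\eta\cdot x)\frac{(\eta_2,-\eta_1)}{|\eta|^2}+O(ah^2\ell_2)\quad\text{in }\|\cdot\|_*.$$
The main term is $O(ah\ell_2)$. So (17) becomes
$$\mu_j=-6a^2\int_{\mathcal T}\frac{\eta_1\eta_2}{\ell_2^2|\eta|^4}\,dt\int z_1z_2\chi^2\sin^2(Mz_1+z_2/h)\,dz+O(a^2h^3).$$
The $z$-integral is $\asymp1$, and the time integrand is positive. That integrand is $\asymp h^2$ while $Mh\le L\le2Mh$, which lasts for a time $\gtrsim1/N$. Hence $|\mu_j|\gtrsim a^2h^2/N\gg a^2h^3$, and packet $j$ is on. ∎

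## 8. Proof of Theorem 3

Let $\omega$ contain all the packets, and let $\omega'$ contain all except packet $0$. By Lemma 4(c),
$$\|u(0)-u'(0)\|_2\lesssim a_0P_0\ll P_0.$$
Packet $0$ is on in $\omega$ and off in $\omega'$. By Proposition 8, every packet is on in one solution and off in the other. In particular $|\mu_n-\mu_n'|\ge a_n^2h_n^3/2$.

At $t_n^{\rm out}$, test $\omega-\omega'$ against $z_1z_2^3$, cut off to a fixed enlargement of $R_n$. By Lemma 6 and (10), no other vorticity meets this rectangle. Integration by parts gives $|\mu_n-\mu_n'|\lesssim P_n^{-5/4}\|u-u'\|_2$. Therefore
$$\|(u-u')(t_n^{\rm out})\|_2\gg P_n^2=P_0^{2\kappa^n}.$$
The time $t_n^{\rm out}\le C_2(n+1)$ depends on neither $N$ nor $\varpi_0$.

Given a large $T$, take $n=\lfloor T/(m_*C_2)\rfloor-1$ and $k=t_n^{\rm out}/T\le1/m_*$. Choose $\varpi_0$ so that $k\varpi_0\in\mathcal O$; functions in $C_c^\infty(\mathcal Q)$ are dense in $\mathcal X$. Replace $\omega$ by the Euler solution $k\omega(kt,x)$, and do the same for $\omega'$.

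The summands have disjoint supports, so both data lie in $\mathcal X$. They converge to $k\varpi_0$ in $L^1$ as $N\to\infty$, and hence lie in $\mathcal O$ for large $N$. Choose $N$ so that $P_0=\delta$. Since $2\kappa^n\le e^{-cT}$ for an absolute $c>0$ and all $T\ge T_0$, Theorem 3 follows. ∎
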